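\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem{question}{Question}

\newcommand{\Reals}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{On the Dispersion of the Gaussian Broadcast Channel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines the second-order coding rates of the scalar Gaussian broadcast channel. Consider $K$ receivers with distinct noise variances, and a boundary point of the capacity region at which all rates are positive. The exact trade-off between the $\sqrt n$ terms of the logarithms of the $K$ message sizes is found for joint and individual error probabilities, both average and maximal. Superposition of nearly spherical codes turns out to be optimal. The converse rests on an entropy power inequality for information contents, derived from the sharpened Young's inequality with weight-dependent constants, as in the work of Ram and Sason. A rigidity property of the near-equality case then identifies the fluctuations of every good code. The same tools give the second-order secrecy rate of the Gaussian wire-tap channel for an explicit range of small error and leakage.
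\end{abstract}

\section{Introduction}

The capacity region of the Gaussian broadcast channel is a classical consequence of the entropy power inequality (EPI). Cover \cite{Cover} introduced superposition coding, and Bergmans \cite{Bergmans} used the EPI to prove its optimality. The EPI compares expected values, whereas performance at a fixed error probability depends on fluctuations. For a single receiver these are understood: the logarithm of the size of the best code is $nC+\sqrt{nV}\,\Phi^{-1}(\varepsilon)+o(\sqrt n)$, where $C$ is the capacity, $V$ is the dispersion, and $\Phi$ is the standard normal distribution function \cite{Hayashi}, \cite{PPV}. See \cite{Tan} for an overview of such results. We now formulate the problem for several receivers. All logarithms are natural.

\begin{definition}[Broadcast code]
Let $K\ge2$. Receiver $k\in\{1,\ldots,K\}$ observes $X+Z_k\in\Reals^n$. The $n$ coordinates of $(Z_1,\ldots,Z_K)$ are i.i.d. centered Gaussian vectors with covariance matrix $\Sigma$, whose diagonal entries are $0<N_1<\cdots<N_K$. A code consists of finite sets $\cM_1,\ldots,\cM_K$, a codeword $x(m)$ with $|x(m)|^2\le nP$ for each $m\in\prod_k\cM_k$, and a decoder of $m_k$ at each receiver $k$. When $m$ is sent, $e_k(m)$ denotes the probability that receiver $k$ errs, and $e(m)$ the probability that at least one receiver errs.
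\end{definition}

The boundary points of the capacity region with positive rates are
\begin{align}\label{eq:R}
R_k=\tfrac12\log\frac{S_k+N_k}{S_{k-1}+N_k},\qquad 0=S_0<S_1<\cdots<S_K=P.
\end{align}

\begin{definition}[Second-order rates]
A vector $L\in\Reals^K$ is achievable at the point \eqref{eq:R} if some sequence of codes satisfies
\begin{align}\label{eq:size}
\log|\cM_k|\ge nR_k+\sqrt n\,L_k-o(\sqrt n),\qquad k=1,\ldots,K,
\end{align}
and meets the chosen error criterion. The \emph{joint} criterion requires the average, or the maximum, of $e(m)$ over $m$ to be at most $\varepsilon+o(1)$. The \emph{individual} criterion requires the average, or the maximum, of $e_k(m)$ to be at most $\varepsilon_k+o(1)$ for every $k$. Here $\varepsilon,\varepsilon_k\in(0,1)$.
\end{definition}

\begin{question}\label{q}
Which vectors $L$ are achievable?
\end{question}

Inner bounds based on superposition coding were given by \"Unsal and Gorce \cite{UG} and by Tuninetti {\em et al.} \cite{TSSD}. The dispersion of a receiver that treats a spherical code as noise goes back to Scarlett, Tan and Durisi \cite{STD}. In the other direction, Fong and Tan \cite{FongTan} proved the strong converse with the Gaussian Poincar\'e inequality, and Liu, van Handel and Verd\'u \cite{LHV} obtained a converse with a term of order $\sqrt n$ by reverse hypercontractivity. These converses allow a positive second-order term at every error probability, while the inner bounds have a negative one at small error probabilities. To our knowledge, Question~\ref{q} has remained open even for $K=2$.

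Theorem~\ref{th:main} answers it for every $K$ and all four criteria. Put
\begin{align}
&b_k=\frac1{S_k+N_k},\qquad c_k=\frac1{S_{k-1}+N_k},\qquad \omega_1=1,\qquad \omega_{k+1}c_{k+1}=\omega_kb_k,\label{eq:omega}\\
&V_k=b_k^2N_k(S_k-S_{k-1})+(c_k-b_k)^2\bigl(S_{k-1}N_k+\tfrac12N_k^2\bigr).\label{eq:V}
\end{align}
For individual maximal errors, and for individual average errors below explicit thresholds, $L$ is achievable if and only if
\begin{align}\label{eq:half}
\sum_{k=1}^K\omega_kL_k\le\sum_{k=1}^K\omega_k\sqrt{V_k}\;\Phi^{-1}(\varepsilon_k).
\end{align}

Our starting point is the treatment of R\'enyi EPIs by Ram and Sason \cite{RamSason}, which builds on Bobkov and Chistyakov \cite{BC} and on the derivation of the EPI from Young's inequality \cite{Lieb}, \cite{DCT}. In \cite{RamSason}, the Young exponents are parametrized by a probability vector, and the constant is kept as an explicit function of this vector. The resulting bound loses little when one summand is much weaker than the other. We use this idea at orders $\alpha=1+O(n^{-1/2})$, where it controls fluctuations of size $\sqrt n$. It lets us move from the noise level of a receiver to a nearby level at a small cost. At the levels strictly between two receivers, we then show that every good code fluctuates like a spherical code.

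Section~\ref{s:tools} collects the tools. Section~\ref{s:epi} proves the EPI for information contents, and Section~\ref{s:rigid} tightens it near equality. Section~\ref{s:bc} answers Question~\ref{q}. Section~\ref{s:wt} treats the wire-tap channel, and Section~\ref{s:sum} is a summary.

\section{Analytical Tools}\label{s:tools}

\subsection{Basic Inequalities}
Let $(B_r)_{r\ge0}$ be a standard Brownian motion in $\Reals^n$, and let $\gamma_r$ be the density of $B_r$. For $\nu>1$, let $\nu'=\nu/(\nu-1)$ and $A_\nu=\nu^{1/\nu}(\nu')^{-1/\nu'}$.

\begin{fact}[Sharpened Young's inequality \cite{Beckner}, \cite{BL}]\label{f:young}
If $\nu_1,\nu_2,\alpha>1$ and $1/\nu_1'+1/\nu_2'=1/\alpha'$, then functions on $\Reals^n$ satisfy
\begin{align*}
\|f*g\|_\alpha\le(A_{\nu_1}A_{\nu_2}/A_\alpha)^{n/2}\,\|f\|_{\nu_1}\|g\|_{\nu_2}.
\end{align*}
\end{fact}

\begin{fact}[Poincar\'e and Gebelein inequalities]\label{f:gauss}
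For smooth $f$, $\Var f(B_r)\le r\,\E|\nabla f(B_r)|^2$. If $0<s<t$, and $f(B_s)$ and $g(B_t)$ are centered square-integrable random vectors, then \cite{Gebelein}
\begin{align*}
\E\langle f(B_s),g(B_t)\rangle\le\sqrt{s/t}\,\bigl(\E|f(B_s)|^2\;\E|g(B_t)|^2\bigr)^{1/2}.
\end{align*}
\end{fact}

\subsection{Information Content and Score}\label{s:setting}
Let $M$ be a random element independent of $B$. Let $X\in\Reals^n$ and $U$ be functions of $M$, where $|X|^2\le nP$ and $U$ takes finitely many values. For $r>0$, put $Y_r=X+B_r$ and let $p_r(\cdot|u)$ be its density given $U=u$. The \emph{information content} and the \emph{score} are
\begin{align*}
\ell_r=-\log p_r(Y_r|U),\qquad \rho_r=-\nabla\log p_r(Y_r|U).
\end{align*}
Write $h_r=\E\ell_r$ and $J_r=\E|\rho_r|^2$. In asymptotic statements the random objects depend on $n$, which may run along a subsequence, while powers and noise levels are fixed.

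\begin{fact}[Score identities \cite{Stam}, \cite{Blachman}]\label{f:score}
\begin{enumerate}
\item $\rho_r=\E[B_r/r\,|\,Y_r,U]$, so $J_r\le n/r$. Also, $\E\langle\rho_r,Y_r\rangle=n$.
\item If $s<t$, then $\rho_t=\E[(B_t-B_s)/(t-s)\,|\,Y_t,U]$.
\item If $s\le t$, and $\rho'$ is the score defined by a function $U'$ of $U$, then $\rho'_t=\E[\rho_s\,|\,Y_t,U']$.
\item $\frac{\mathrm d}{\mathrm dr}h_r=\frac12J_r$.
\end{enumerate}
\end{fact}

Items~2) and~3) follow from Item~1) and $\E[B_s|M,B_t]=\frac stB_t$. By Items~3) and~4), $h_r$ is concave in $r$. When concave functions converge to a differentiable function, so do their derivatives. Hence, if $h_r/n\to\frac12\log(S+r)+\text{const}$ on an interval, then in its interior
\begin{align}\label{eq:J}
J_r/n\to 1/(S+r).
\end{align}

The next lemma plays the role of passing to a constant-composition subcode. When we \emph{restrict} to an event $\cA$ determined by $M$, we replace the law of $M$ by its conditional law, and we recompute $p_r$, $\ell_r$ and $\rho_r$ accordingly.

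\begin{lemma}\label{l:hom}
Restriction to an event of probability $\beta$ changes $\ell_r$ by at most $\log(2/\beta)+2$ in the $L^2$ norm of the new law. Moreover, given a fixed number of pairs $(U,r)$, one can restrict to an event of probability $n^{-O(1)}$ so that the following properties hold:
\begin{enumerate}
\item For each pair, $\Var\E[\ell_r|M]=o(n)$ and $\Var\ell_r=O(n)$.
\item $\Var\langle q,q'\rangle=o(n^2)$ whenever $q$ and $q'$ are taken from among $X$ and the vectors $\E[\rho_r|M]$ of the given pairs.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{a:hom}.
\end{IEEEproof}

\subsection{The Gaussian Limit}
For $v,z\in\Reals^n$, define
\begin{align*}
\Gamma_r(v,z)=n^{-1/2}\Bigl(\langle v,z\rangle+\tfrac12\bigl(|z|^2-nr\bigr)\Bigr).
\end{align*}
Let $G_{i,k}$, for $0\le i\le K$ and $1\le k\le K$, be centered and jointly Gaussian, and define $W=(W_1,\ldots,W_K)$, by
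\begin{align}\label{eq:W}
\E[G_{i,k}G_{j,l}]=\min(S_i,S_j)\,\Sigma_{kl}+\tfrac12\Sigma_{kl}^2,\qquad W_k=b_kG_{k,k}-c_kG_{k-1,k}.
\end{align}
Then $\Var W_k=V_k>0$.

\begin{lemma}\label{l:clt}
Let $K\ge1$, and let $v_0=0,v_1,\ldots,v_K$ be random vectors, independent of the noises, such that $\langle v_i,v_j\rangle/n\to\min(S_i,S_j)$ in probability. Then the variables
\begin{align}\label{eq:Wn}
W_k^{(n)}=b_k\Gamma_{N_k}(v_k,Z_k)-c_k\Gamma_{N_k}(v_{k-1},Z_k)
\end{align}
converge jointly in law to $W$.
\end{lemma}
\begin{IEEEproof}
By conditioning and passing to subsequences, we may take the $v_i$ deterministic. Rotate them into the span of the first $K$ coordinates. The linear parts of the $\Gamma_{N_k}(v_i,Z_k)$ are Gaussian, depend on these coordinates only, and have covariances $\langle v_i,v_j\rangle\Sigma_{kl}/n$. Up to vanishing terms, the quadratic parts depend only on the other coordinates. By the central limit theorem, they converge to a Gaussian vector with covariances $\frac12\Sigma_{kl}^2$.
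\end{IEEEproof}

Given $\sigma\in(0,\infty)^K$, $w\in[0,\infty)^K$ and $\Lambda\in\Reals$, put
\begin{align}\label{eq:g}
g(w,\Lambda)=\inf\Bigl\{\sum_kw_k\Phi(y_k)\colon\ \sigma\cdot y\ge\Lambda\Bigr\}.
\end{align}
Sending one coordinate to $+\infty$ and the others to $-\infty$ shows that $g(w,\Lambda)\le\min_kw_k$.

\begin{lemma}\label{l:small}
Suppose that
\begin{align}\label{eq:small}
0<\varepsilon_k<\Phi\Bigl(-\sqrt{2\log\bigl((\sigma_1+\cdots+\sigma_K)/\sigma_k\bigr)}\,\Bigr),\qquad k=1,\ldots,K.
\end{align}
If $\Lambda>\sum_k\sigma_k\Phi^{-1}(\varepsilon_k)$, then $\sum_kw_k\varepsilon_k<g(w,\Lambda)$ for some $w\in(0,\infty)^K$.
\end{lemma}
\begin{IEEEproof}
Let $z_k=\Phi^{-1}(\varepsilon_k)<0$ and $w_k=\sigma_k/\Phi'(z_k)$, and let $\sigma\cdot y\ge\Lambda$. If all $y_k\le0$, the convexity of $\Phi$ on $(-\infty,0]$ gives $\sum_kw_k(\Phi(y_k)-\varepsilon_k)\ge\Lambda-\sigma\cdot z>0$. Otherwise,
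\begin{align*}
\sum_kw_k\Phi(y_k)\ge\tfrac12\min_kw_k>\sqrt{\pi/2}\,\sum_k\sigma_k\ge\sum_kw_k\varepsilon_k,
\end{align*}
by \eqref{eq:small} and the bound $\Phi/\Phi'\le\sqrt{\pi/2}$ on $(-\infty,0]$. Neither margin depends on $y$.
\end{IEEEproof}

\section{An EPI for Information Contents}\label{s:epi}
In the setting of Section~\ref{s:setting}, fix a nominal power $S\ge0$ and define
\begin{align}\label{eq:Xi}
\Xi_r=\frac{S+r}{\sqrt n}\Bigl(\ell_r-\frac n2\log\bigl(2\pi e(S+r)\bigr)\Bigr).
\end{align}
To first order, this is $\sqrt n/2$ times the excess of the random entropy power $e^{2\ell_r/n}/(2\pi e)$ over $S+r$.

\begin{theorem}\label{th:epi}
If $0<s<t$ and $0<\kappa\le\frac{\sqrt n}{2(S+t)}$, then
\begin{align}\label{eq:mgf}
\E\exp\bigl(\kappa(\Xi_s-\Xi_t)\bigr)\le\exp\bigl(\kappa^2(t-s)(S+t)\bigr).
\end{align}
In particular:
\begin{enumerate}
\item $\E\Xi_r$ is non-decreasing in $r$.
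\item For $0<\zeta\le(t-s)\sqrt n$, \ $\PP[\Xi_s>\Xi_t+\zeta]\le\exp\bigl(-\frac{\zeta^2}{4(t-s)(S+t)}\bigr)$.
\end{enumerate}
\end{theorem}

\begin{IEEEproof}
Let $\theta=\kappa(S+t)/\sqrt n\le\frac12$ and $\lambda=(t-s)/(S+t)$. Choose the exponents by
\begin{align*}
1/\alpha'=\theta,\qquad 1/\nu_1'=\theta_1:=\theta(1-\lambda),\qquad 1/\nu_2'=\theta\lambda.
\end{align*}
Thus the weights $(1-\lambda,\lambda)$ are proportional to the nominal entropy powers of $Y_s$ and $B_t-B_s$. Fix $u$ and write $p_r=p_r(\cdot|u)$. H\"older's inequality and Fact~\ref{f:young} give
\begin{align}
\E\bigl[e^{\theta_1\ell_s-\theta\ell_t}\,\big|\,U=u\bigr]
&=\int\bigl(p_s^{1/\nu_1}*\gamma_{t-s}\bigr)\,p_t^{1/\alpha'}
\le\bigl\|p_s^{1/\nu_1}*\gamma_{t-s}\bigr\|_\alpha\nonumber\\
&\le(A_{\nu_1}A_{\nu_2}/A_\alpha)^{n/2}\,\|\gamma_{t-s}\|_{\nu_2}.\label{eq:Y}
\end{align}
For $x=1/\nu'$, we have
\begin{align*}
\log A_\nu=x\log x-(1-x)\log(1-x),\qquad
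\tfrac2n\log\|\gamma_\tau\|_\nu=(1-x)\log(1-x)-x\log(2\pi\tau).
\end{align*}
Hence $\frac2n$ times the logarithm of the right side of \eqref{eq:Y} equals
\begin{align}\label{eq:Y2}
\theta_1\log(1-\lambda)-\theta\lambda\log\bigl(2\pi(S+t)\bigr)+(1-\theta)\log(1-\theta)-(1-\theta_1)\log(1-\theta_1).
\end{align}
Since $S+s=(1-\lambda)(S+t)$, definition \eqref{eq:Xi} yields
\begin{align}\label{eq:Y3}
\kappa(\Xi_s-\Xi_t)=\theta_1\ell_s-\theta\ell_t+\tfrac n2\Bigl(\theta\lambda\log\bigl(2\pi e(S+t)\bigr)-\theta_1\log(1-\lambda)\Bigr).
\end{align}
Averaging over $u$ and combining \eqref{eq:Y}--\eqref{eq:Y3}, we get
\begin{align}
\tfrac2n\log\E e^{\kappa(\Xi_s-\Xi_t)}
&\le\theta\lambda+(1-\theta)\log(1-\theta)-(1-\theta_1)\log(1-\theta_1)\nonumber\\
&=\int_{\theta_1}^{\theta}\log\frac1{1-x}\,\mathrm dx\le2\lambda\theta^2,\label{eq:loss}
\end{align}
which is \eqref{eq:mgf}. Item~1) follows from Jensen's inequality as $\kappa\downarrow0$. Item~2) follows from Markov's inequality with $\kappa=\zeta/(2(t-s)(S+t))$.
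\end{IEEEproof}

\begin{remark}
Item~1) is the linear form of the EPI with a Gaussian summand. The essential feature of \eqref{eq:loss} is the factor $\lambda$, which comes from keeping the dependence of Young's constant on the weights, as in \cite{RamSason}. A constant that is uniform in the weights would leave a loss of order $\sqrt n$ in $\ell_r$, however close $s$ and $t$ are.
\end{remark}

\section{A Further Tightening Near Equality}\label{s:rigid}
The Poincar\'e inequality was used in \cite{PV} and \cite{FongTan} to bound the variance of an information content. We apply it after subtracting an explicit quadratic function, and so identify the fluctuation itself. The proof combines the projection argument of \cite{Blachman} with maximal correlation; related arguments for the central limit theorem appear in \cite{JB} and \cite{Courtade}. Unlike in stability theorems for the EPI (see, e.g., \cite{EGK}), we do not claim that $Y_r$ is close in law to a Gaussian vector.

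\begin{theorem}\label{th:rigid}
Let $0<s<t$, and suppose that \eqref{eq:J} holds for $r\in\{s,t\}$. Put $v=(S+s)\,\E[\rho_s|M]$. Then, for $r\in\{s,t\}$:
\begin{enumerate}
\item $\E|(S+r)\rho_r-v-B_r|^2=o(n)$, and $\E|v|^2=nS+o(n)$.
\item $\Xi_r-\E[\Xi_r|M]-\Gamma_r(v,B_r)\to0$ in $L^2$.
\end{enumerate}
\end{theorem}

\begin{IEEEproof}
Let $F_r=(S+r)\rho_r-B_r$. By Fact~\ref{f:score}, $(S+t)\rho_t$ is the conditional expectation of $(S+s)\rho_s+B_t-B_s$ given $(Y_t,U)$. Since $B_t-B_s$ is independent of $\rho_s$,
\begin{align*}
\E|F_s-F_t|^2=(S+s)^2J_s+n(t-s)-(S+t)^2J_t=o(n).
\end{align*}
Given $M$, the vector $F_r$ is a function of $B_r$ alone. Let $\tilde F_r=F_r-\E[F_r|M]$, and note that $\E[F_s|M]=v$. Gebelein's inequality, applied conditionally on $M$, gives
\begin{align*}
\E|F_s-F_t|^2\ge\E\bigl|v-\E[F_t|M]\bigr|^2+\bigl(1-\sqrt{s/t}\bigr)\bigl(\E|\tilde F_s|^2+\E|\tilde F_t|^2\bigr).
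\end{align*}
Therefore $\E|F_r-v|^2=o(n)$ for both values of $r$. It follows that $\E|v|^2+ns=(S+s)^2J_s+o(n)$, which completes Item~1).

Given $M$, the gradient of $\Xi_r-\Gamma_r(v,B_r)$ with respect to $B_r$ is $(F_r-v)/\sqrt n$, and $\Gamma_r(v,B_r)$ has mean zero. Item~2) now follows from the Poincar\'e inequality.
\end{IEEEproof}

Theorem~\ref{th:rigid} cannot be used at the noise level of a receiver, where $J_r/n$ may jump in the limit. Theorem~\ref{th:epi} carries one half of its conclusion to that level, and this is the half that a converse needs.

\begin{corollary}\label{c:sand}
Let $0<N<N'$, $0<\eta<\frac12(N'-N)$, $s=N+\eta$ and $t=N'-\eta$. Suppose that $\E\Xi_N$ is bounded below, $\E\Xi_{N'}$ is bounded above, and $\Var\E[\Xi_r|M]\to0$ for $r\in\{s,t\}$. Then $T=\E\Xi_s$ is bounded and Theorem~\ref{th:rigid} applies. For every $\zeta>0$, each of the inequalities
\begin{align}\label{eq:sand}
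\Xi_N\le T+\Gamma_N(v,B_N)+\zeta,\qquad \Xi_{N'}\ge T+\Gamma_{N'}(v,B_{N'})-\zeta
\end{align}
fails with probability at most $45\eta(S+N')/\zeta^2+o(1)$.
\end{corollary}

\begin{IEEEproof}
By Item~1) of Theorem~\ref{th:epi}, $\E\Xi_r$ is bounded on $[N,N']$. Thus $h_r/n\to\frac12\log(2\pi e(S+r))$ there, and \eqref{eq:J} holds at $s$ and $t$. By Theorem~\ref{th:rigid} and $\E\Xi_t\ge T$, with probability tending to one,
\begin{align*}
\Xi_s\le T+\Gamma_s(v,B_s)+\zeta/3,\qquad \Xi_t\ge T+\Gamma_t(v,B_t)-\zeta/3.
\end{align*}
By Item~2) of Theorem~\ref{th:epi} and $e^{-x}\le1/x$, each of $\Xi_N\le\Xi_s+\zeta/3$ and $\Xi_t\le\Xi_{N'}+\zeta/3$ fails with probability at most $36\eta(S+N')/\zeta^2$ for large $n$.

Finally, $r\mapsto\Gamma_r(v,B_r)$ is a martingale with variance $r\,\E|v|^2/n+r^2/2$. Its increments over $[N,s]$ and $[t,N']$ have variance at most $\eta(S+N')+o(1)$. Each therefore exceeds $\zeta/3$ in modulus with probability at most $9\eta(S+N')/\zeta^2+o(1)$.
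\end{IEEEproof}

\section{The Second-Order Region}\label{s:bc}
Fix the point \eqref{eq:R}, and put $\sigma_k=\omega_k\sqrt{V_k}$. Let $\mathcal E(\Lambda)$ be the closed convex hull of all vectors in $\Reals^K$ that dominate $(\Phi(y_1),\ldots,\Phi(y_K))$ coordinatewise for some $y$ with $\sigma\cdot y=\Lambda$.

\begin{theorem}\label{th:main}
Let $\omega$ and $W$ be given by \eqref{eq:omega} and \eqref{eq:W}, and let $L\in\Reals^K$.
\begin{enumerate}
\item Under the joint criterion, average or maximal, $L$ is achievable if and only if
\begin{align}\label{eq:joint}
\omega\cdot L\le\max\bigl\{\omega\cdot a\colon\ \PP[W_k\ge a_k\text{ for all }k]\ge1-\varepsilon\bigr\}.
\end{align}
\item Under the individual maximal criterion, $L$ is achievable if and only if \eqref{eq:half} holds.
\item Under the individual average criterion, $L$ is achievable if and only if $(\varepsilon_1,\ldots,\varepsilon_K)\in\mathcal E(\omega\cdot L)$.
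\item If \eqref{eq:small} holds, the condition in Item~3) is equivalent to \eqref{eq:half}.
\end{enumerate}
\end{theorem}

The theorem follows from two matching propositions. For $\mathcal I\subseteq\{1,\ldots,K\}$, let $\mathcal C_{\mathcal I}$ be the event that all receivers in $\mathcal I$ decode correctly, and let $\Psi_{\mathcal I}(a)=\PP[W_k\ge a_k\text{ for all }k\in\mathcal I]$. The function $\Psi_{\mathcal I}$ is Lipschitz because each $V_k$ is positive.

\subsection{The Converse Part}

\begin{proposition}\label{p:conv}
Consider codes satisfying \eqref{eq:size}, and let $\delta,\zeta>0$. For large $n$, let $\cA_n$ contain at least a fraction $\delta$ of all message tuples, with $e_k(m)\le1-\delta$ for all $m\in\cA_n$ and all $k$. Then there are non-empty sets $\cA_n'\subseteq\cA_n$ and a vector $a$ with $\omega\cdot a=\omega\cdot L$ such that, along a subsequence and for $M$ uniform on $\cA_n'$,
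\begin{align}\label{eq:conv}
\limsup\PP[\mathcal C_{\mathcal I}]\le\Psi_{\mathcal I}(a)+\zeta\qquad\text{for every }\mathcal I.
\end{align}
\end{proposition}

\begin{IEEEproof}
It suffices to prove \eqref{eq:conv} with $C\zeta$ in place of $\zeta$, where $C$ denotes constants that depend only on the $S_k$ and $N_k$. By appending one coordinate, which the decoders ignore, we may assume that $|x(m)|^2=nP$ for all $m$. This does not affect \eqref{eq:size}.

Choose $0<\eta<\frac12\min_k(N_{k+1}-N_k)$ with $45\eta(P+N_K)\le\zeta^3$. For $1\le k<K$, let $s_k=N_k+\eta$ and $t_k=N_{k+1}-\eta$. Start with $M$ uniform on $\cA_n$, and let $X=x(M)$ and $U_k=(M_{k+1},\ldots,M_K)$ for $0\le k\le K$. Apply Lemma~\ref{l:hom} to the pairs $(U_k,r)$ with $1\le k<K$ and $r\in\{N_k,s_k,t_k,N_{k+1}\}$. Now $M$ is uniform on a set $\cA_n'$ that contains a fraction $\beta\ge n^{-O(1)}$ of all tuples.

For $0\le k<K$, let $p^k_r,\ell^k_r,\rho^k_r,\Xi^k_r$ be defined by $U_k$ and the nominal power $S_k$. For $k=K$, put $p^K_r=\gamma_{P+r}$ and $\ell^K_r=-\log\gamma_{P+r}(Y_r)$, and define $\Xi^K_r$ by \eqref{eq:Xi} with $S=P$. With $v_0=0$ and $v_K=X$,
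\begin{align}\label{eq:ends}
\Xi^0_r=\Gamma_r(v_0,B_r),\qquad \Xi^K_r=\Gamma_r(v_K,B_r).
\end{align}
Until the last step, we represent $Z_k$ by $B_{N_k}$.

{\em Step 1: A necessary condition for decoding.} By \eqref{eq:R} and \eqref{eq:Xi},
\begin{align*}
\ell^k_{N_k}-\ell^{k-1}_{N_k}=nR_k+\sqrt n\,I_k,\qquad I_k:=b_k\Xi^k_{N_k}-c_k\Xi^{k-1}_{N_k}.
\end{align*}
We argue as in \cite{VH}. Each value $(m_k,u)$ of $U_{k-1}$ has probability at most $(\beta\prod_{j\ge k}|\cM_j|)^{-1}$. The decoding sets $\mathcal D(m_k)$ of receiver $k$ are disjoint, so for $\tau>0$
\begin{align}\label{eq:VH}
\PP\bigl[\mathcal C_{\{k\}},\ \ell^k_{N_k}-\ell^{k-1}_{N_k}\le\log\tau\bigr]
\le\sum_{m_k,u}\frac{\tau\int_{\mathcal D(m_k)}p^k_{N_k}(y|u)\,\mathrm dy}{\beta\prod_{j\ge k}|\cM_j|}\le\frac{\tau}{\beta|\cM_k|}.
\end{align}
Taking $\tau=\beta|\cM_k|/n$ and using \eqref{eq:size} gives
\begin{align}\label{eq:nec}
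\PP\bigl[\mathcal C_{\{k\}},\ I_k<L_k-\zeta\bigr]\to0.
\end{align}

{\em Step 2: Near equality in the EPI.} We have $\PP[\mathcal C_{\{k\}}]\ge\delta$ and $\Var I_k=O(1)$. Thus \eqref{eq:nec} and Chebyshev's inequality show that $\E I_k$ is bounded below. Together with Theorem~\ref{th:epi}, this gives
\begin{align*}
b_k\,\E\Xi^k_{N_k}\ge c_k\,\E\Xi^{k-1}_{N_k}-O(1)\quad(1\le k\le K),\qquad
\E\Xi^k_{N_{k+1}}\ge\E\Xi^k_{N_k}\quad(1\le k<K).
\end{align*}
By \eqref{eq:ends}, this chain starts with $\E\Xi^0_{N_1}=0$ and ends with $\E\Xi^K_{N_K}=0$, so all its terms are bounded. Corollary~\ref{c:sand} therefore applies to $\Xi^k$ on $[N_k,N_{k+1}]$ for $1\le k<K$. It provides vectors $v_k$, which are functions of $M$, and bounded numbers $\E\Xi^k_{s_k}$. Pass to a subsequence on which these numbers converge to limits $T_k$, and put $T_0=T_K=0$.

{\em Step 3: The Gram matrix.} Let $1\le j\le k<K$. Item~3) of Fact~\ref{f:score} and \eqref{eq:J} give
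\begin{align*}
\E\langle\rho^j_{s_j},\rho^k_{s_k}\rangle=\E|\rho^k_{s_k}|^2=\frac n{S_k+s_k}+o(n).
\end{align*}
By Item~1) of Theorem~\ref{th:rigid}, this means that $\E\langle v_j+B_{s_j},v_k+B_{s_k}\rangle=n(S_j+s_j)+o(n)$. Hence $\E\langle v_j,v_k\rangle=nS_j+o(n)$. The same conclusion for $k=K$ follows from $\E\langle\rho^j_{s_j},X+B_{s_j}\rangle=n$, and $|v_K|^2=nS_K$. By Item~2) of Lemma~\ref{l:hom}, the vectors $v_k$ satisfy the hypothesis of Lemma~\ref{l:clt}.

{\em Step 4: Conclusion.} Define
\begin{align}\label{eq:a}
a_k=L_k-b_kT_k+c_kT_{k-1}.
\end{align}
By \eqref{eq:omega}, the sum $\sum_k\omega_k(b_kT_k-c_kT_{k-1})$ telescopes to zero, so $\omega\cdot a=\omega\cdot L$. Bound $\Xi^k_{N_k}$ from above and $\Xi^{k-1}_{N_k}$ from below by \eqref{eq:sand}, or by \eqref{eq:ends} at the two ends of the chain. Then \eqref{eq:nec} yields
\begin{align*}
\limsup\PP\bigl[\mathcal C_{\{k\}},\ W^{(n)}_k<a_k-C\zeta\bigr]\le2\zeta,
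\end{align*}
with $W_k^{(n)}$ as in \eqref{eq:Wn}. This event involves only $M$ and the noise of receiver $k$. The bound thus remains valid under the actual joint law of $(Z_1,\ldots,Z_K)$. The union bound and Lemma~\ref{l:clt} give $\limsup\PP[\mathcal C_{\mathcal I}]\le\Psi_{\mathcal I}(a)+C\zeta$.
\end{IEEEproof}

\subsection{The Direct Part}
The direct part uses superposition coding, as in \cite{Cover}, \cite{UG} and \cite{TSSD}. We need a version with maximal errors and several power allocations.

\begin{proposition}\label{p:ach}
Let $a^1,\ldots,a^D$ satisfy $\omega\cdot a^d=\omega\cdot L$. There are message sets satisfying \eqref{eq:size}, decoders, and $D$ encoders sharing these decoders, such that with the $d$th encoder
\begin{align*}
\liminf_{n\to\infty}\ \min_m\PP[\mathcal C_{\mathcal I}\,|\,M=m]\ge\Psi_{\mathcal I}(a^d)\qquad\text{for every }\mathcal I.
\end{align*}
\end{proposition}
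\begin{IEEEproof}
See Appendix~\ref{a:ach}.
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{th:main}}
\begin{itemize}
\item {\em Item 1).} The constraint set in \eqref{eq:joint} is closed and bounded above, so the maximum is attained. If \eqref{eq:joint} holds, lower one coordinate of a maximizer until $\omega\cdot a=\omega\cdot L$. Proposition~\ref{p:ach} then gives achievability with maximal error.

Conversely, let $L$ be achievable with average error, and let $0<\zeta<(1-\varepsilon)/3$. By Markov's inequality, $\cA_n=\{m\colon e(m)\le\varepsilon+\zeta\}$ satisfies the hypothesis of Proposition~\ref{p:conv}. We obtain $a$ with $\omega\cdot a=\omega\cdot L$ and $\Psi_{\{1,\ldots,K\}}(a)\ge1-\varepsilon-2\zeta$. These two conditions confine $a$ to a bounded set, and a limit point as $\zeta\downarrow0$ proves \eqref{eq:joint}.

\item {\em Item 2).} If \eqref{eq:half} holds, apply Proposition~\ref{p:ach} with $a_k\le\sqrt{V_k}\,\Phi^{-1}(\varepsilon_k)$ and $\omega\cdot a=\omega\cdot L$. Conversely, apply Proposition~\ref{p:conv} to the set of all tuples. With $\mathcal I=\{k\}$, it gives $a_k\le\sqrt{V_k}\,\Phi^{-1}(\varepsilon_k+\zeta)$. Multiply by $\omega_k$, sum over $k$, and let $\zeta\downarrow0$.

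\item {\em Item 3).} Divide the message tuples into $D$ classes, and use the $d$th encoder of Proposition~\ref{p:ach} on the $d$th class. This achieves any convex combination of the error vectors $(\Phi(a^d_k/\sqrt{V_k}))_k$. A diagonal argument covers the closure.

Conversely, suppose that $L$ is achievable and $(\varepsilon_k)_k\notin\mathcal E(\omega\cdot L)$. Separation gives $w\ge0$ and a number $g'$ with
\begin{align*}
\sum_kw_k\varepsilon_k<g'<g(w,\omega\cdot L)\le\min_kw_k.
\end{align*}
By Markov's inequality, $\cA_n=\{m\colon\sum_kw_ke_k(m)\le g'\}$ contains a fraction of the tuples that is bounded away from zero. On this set, $e_k(m)\le g'/w_k<1$. Proposition~\ref{p:conv} gives
\begin{align*}
g'\ge\sum_kw_k\bigl(\Phi(a_k/\sqrt{V_k})-\zeta\bigr)\ge g(w,\omega\cdot L)-\zeta\sum_kw_k,
\end{align*}
which is impossible for small $\zeta$.

\item {\em Item 4).} If \eqref{eq:half} holds, then $(\varepsilon_k)_k\in\mathcal E(\omega\cdot L)$ by definition. Otherwise, Lemma~\ref{l:small} separates $(\varepsilon_k)_k$ from this set. \hfill$\blacksquare$
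\end{itemize}

\begin{example}
Let $K=2$, $P=10$, $N_1=1$, $N_2=4$ and $S_1=2$. Then $\omega=(1,2)$, $V_1=\frac49$ and $V_2=\frac{136}{441}$. Condition \eqref{eq:small} holds whenever $\varepsilon_1\le0.08$ and $\varepsilon_2\le0.16$. For $\varepsilon_1=\varepsilon_2=10^{-3}$, average or maximal, the largest achievable value of $L_1+2L_2$ is approximately $-5.49$.
\end{example}

\section{Example: The Gaussian Wire-Tap Channel}\label{s:wt}
The secrecy capacity of the Gaussian wire-tap channel is another classical consequence of the EPI \cite{LH}. A uniform message $U\in\cM$ is mapped by a stochastic encoder to $X$, with $|X|^2\le nP$. It must be decoded from $Y_{N_1}$ with average error probability at most $\varepsilon_1$. For the eavesdropper, with $N_2>N_1$, the total variation distance between the law of $(U,Y_{N_2})$ and the product of its marginals must be at most $\varepsilon_2$. Let $M^*(n)$ be the largest possible $|\cM|$. In this section,
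\begin{align*}
C_k=\tfrac12\log\Bigl(1+\frac P{N_k}\Bigr),\qquad \sigma_k^2=\frac{P(P+2N_k)}{2(P+N_k)^2},\qquad k=1,2.
\end{align*}

\begin{theorem}\label{th:wt}
If $\varepsilon_1,\varepsilon_2$ satisfy \eqref{eq:small}, then
\begin{align}\label{eq:wt}
\log M^*(n)=n(C_1-C_2)+\sqrt n\,\bigl(\sigma_1\Phi^{-1}(\varepsilon_1)+\sigma_2\Phi^{-1}(\varepsilon_2)\bigr)+o(\sqrt n).
\end{align}
\end{theorem}

Yang, Schaefer and Poor \cite{YSP} proved that $\log M^*(n)$ is at least the right side of \eqref{eq:wt} whenever $\varepsilon_1+\varepsilon_2<1$. Their converse has a different second-order term, which is a multiple of $\Phi^{-1}(\varepsilon_1+\varepsilon_2)$. We prove the matching upper bound.

\begin{IEEEproof}
Suppose that $\log|\cM|\ge n(C_1-C_2)+\sqrt n\,\Lambda$ along a subsequence, where $\Lambda>\sum_k\sigma_k\Phi^{-1}(\varepsilon_k)$. By Lemma~\ref{l:small}, there are $w$ and $g'$ with $\sum_kw_k\varepsilon_k<g'<g(w,\Lambda)\le\min_kw_k$.

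Take $M=(U,X)$. Let $\ell_r$ be the information content with no conditioning, let $\ell_r^U$ be the one given $U$, and put $\imath_r=\ell_r-\ell^U_r$. The events
\begin{align*}
\mathcal F_1=\{\imath_{N_1}<\log(|\cM|/n)\},\qquad\mathcal F_2=\{\imath_{N_2}>\log n\}
\end{align*}
satisfy $\PP[\mathcal F_k]\le\varepsilon_k+1/n$. For $k=1$ this follows as in \eqref{eq:VH}. For $k=2$ it holds because $\mathcal F_2$ has probability at most $1/n$ under the product of the marginals.

Fix $\zeta>0$, choose $\eta$ as in Proposition~\ref{p:conv}, and put $s=N_1+\eta$ and $t=N_2-\eta$. Restrict to the event $\{\sum_kw_k\PP[\mathcal F_k|M]\le g'\}$, whose probability is bounded away from zero. Then apply Lemma~\ref{l:hom} to both information contents at $r\in\{N_1,s,t,N_2\}$. Altogether, $\imath_r$ changes by $O(\log n)$ in $L^2$. Under the new law, the events
\begin{align*}
\mathcal F_1'=\{\imath_{N_1}<n(C_1-C_2)+\sqrt n\,(\Lambda-\zeta)\},\qquad\mathcal F_2'=\{\imath_{N_2}>\sqrt n\,\zeta\}
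\end{align*}
therefore satisfy $\limsup\sum_kw_k\PP[\mathcal F_k']\le g'$. In particular, both probabilities stay away from one.

Define $\Xi_r$ from $\ell_r$ with $S=P$, and let $\Upsilon_r=n^{-1/2}(\ell^U_r+\log\gamma_r(B_r)-nC_2)$. Then
\begin{align}\label{eq:iw}
\frac{\imath_{N_k}-n(C_k-C_2)}{\sqrt n}=\frac{\Xi_{N_k}}{P+N_k}-\frac{\Gamma_{N_k}(0,B_{N_k})}{N_k}-\Upsilon_{N_k}.
\end{align}
The quantity $\exp(\ell^U_r)\gamma_r(B_r)$ is the density of $P_{X|Y_r,U}$ relative to $P_{X|U}$, evaluated at $X$. For $r<r'$, the law of $X$ given $(U,Y_r,Y_{r'})$ is $P_{X|Y_r,U}$. Hence
\begin{align}\label{eq:dp}
\E\exp\bigl(\sqrt n\,(\Upsilon_{r'}-\Upsilon_r)\bigr)=1,
\end{align}
and $\E\Upsilon_r$ is non-increasing. The terms of \eqref{eq:iw} have bounded variances, so Chebyshev's inequality gives
\begin{align*}
\frac{\E\Xi_{N_1}}{P+N_1}+O(1)\ge\E\Upsilon_{N_1}\ge\E\Upsilon_{N_2}\ge\frac{\E\Xi_{N_2}}{P+N_2}-O(1).
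\end{align*}
Moreover, $\E\Xi_{N_1}\le\E\Xi_{N_2}\le0$ by Theorem~\ref{th:epi} and the power constraint. Since $N_1<N_2$, all four means are bounded. Thus Corollary~\ref{c:sand} applies to $\Xi$. Pass to a subsequence on which $\E\Xi_s\to T\le0$ and $\E\Upsilon_s\to\mu$.

As $\E\Upsilon_r$ is bounded on $[N_1,N_2]$, \eqref{eq:J} holds at $s$ for the score $\rho^U$ given $U$, with $S=0$. Fact~\ref{f:score} gives $\E|\rho^U_s-B_s/s|^2=n/s-\E|\rho^U_s|^2=o(n)$. The Poincar\'e inequality and Lemma~\ref{l:hom} then show that $\Upsilon_s\to\mu$ in probability. By \eqref{eq:dp}, $\Upsilon_{N_1}\ge\mu-\zeta$ and $\Upsilon_{N_2}\le\mu+\zeta$ with probability tending to one.

By Theorem~\ref{th:rigid} and Lemma~\ref{l:hom}, $|v|^2/n\to P$ in probability. Lemma~\ref{l:clt} with a single receiver shows that $\Gamma_{N_k}(v,B_{N_k})/(P+N_k)-\Gamma_{N_k}(0,B_{N_k})/N_k$ converges in law to $\mathcal N(0,\sigma_k^2)$. Substituting \eqref{eq:sand} into \eqref{eq:iw}, we obtain $\liminf\PP[\mathcal F_k']\ge\Phi(y_k)-C\zeta$, where $C$ depends only on $P,N_1,N_2$, and
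\begin{align*}
\sigma_1y_1=\Lambda+\mu-\frac T{P+N_1},\qquad\sigma_2y_2=\frac T{P+N_2}-\mu.
\end{align*}
Since $T\le0$, we have $\sigma\cdot y\ge\Lambda$. Consequently $g'\ge g(w,\Lambda)-C\zeta(w_1+w_2)$, which is impossible for small $\zeta$.
\end{IEEEproof}

\section{Summary}\label{s:sum}
Theorem~\ref{th:main} gives the exact second-order region of the $K$-receiver Gaussian broadcast channel under four error criteria. Theorem~\ref{th:wt} gives the second-order secrecy rate of the Gaussian wire-tap channel in the range \eqref{eq:small}. Both converses have the same two ingredients. Near equality in the EPI fixes the fluctuations of the information content at intermediate noise levels, and the sharpened Young's inequality with unbalanced weights transfers them to the receivers.

The results assume distinct noise variances and a power constraint on each codeword. Boundary points with a zero rate are not treated, and the argument gives no rate for the $o(\sqrt n)$ remainder.

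\appendices

\section{Proof of Lemma~\ref{l:hom}}\label{a:hom}
Mark the quantities after restriction to $\cA$ by a bar. Let $\beta_u=\PP[\cA|U=u]$ and $\Delta=\ell_r-\bar\ell_r=\log(\bar p_r/p_r)(Y_r|U)$. Then $\bar\E e^{-\Delta}=1$. Since $\bar p_r(\cdot|u)\le p_r(\cdot|u)/\beta_u$, we also have $\bar\E e^{\Delta}\le\bar\E[1/\beta_U]\le1/\beta$. It follows that $\bar\PP[|\Delta|>\log(2/\beta)+x]\le e^{-x}$ for $x\ge0$, which proves the first assertion.

The density $p_r(\cdot|u)$ is a mixture of translates of $\gamma_r$ by vectors of norm at most $\sqrt{nP}$. Therefore
\begin{align*}
0\le\ell_r-\tfrac n2\log(2\pi r)\le\frac{(|B_r|+2\sqrt{nP})^2}{2r},\qquad|\rho_r|\le\frac{|B_r|+2\sqrt{nP}}r.
\end{align*}
Thus the vectors $q$ of Item~2) are uniformly $O(\sqrt n)$, and the numbers $\E[\ell_r|M]$ and $\langle q,q'\rangle$ are uniformly $O(n)$. The integer parts of these finitely many numbers divide the range of $M$ into $n^{O(1)}$ cells. Restrict to a most probable cell. On it, each of the original numbers varies by at most one.

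By the first assertion, $\E[\ell_r|M]$ changes by $O(\log n)$ in $L^2$, so its new variance is $O(\log^2n)$. The Poincar\'e inequality gives $\bar\E\Var(\bar\ell_r|M)\le r\bar J_r\le n$. This proves Item~1).

Gaussian integration by parts gives $\E[\rho_r|M]=\E[\ell_rB_r|M]/r$, and Bessel's inequality gives $|\E[\Delta B_r|M]|^2\le r\,\E[\Delta^2|M]$. Hence each vector $q$ changes by $O(\log n)$ in $L^2$, and each inner product by $O(\sqrt n\log n)$. This proves Item~2).

\section{Proof of Proposition~\ref{p:ach}}\label{a:ach}
Let $\cM_k$ be the cyclic group of order $\lceil\exp(nR_k+\sqrt n\,L_k)\rceil$. For each $d$, solve \eqref{eq:a} with $a=a^d$ recursively, starting from $T_0=0$. The equality $\omega\cdot a^d=\omega\cdot L$ forces $T_K=0$. Put $\tilde S_k=S_k+2T_k/\sqrt n$ for $k<K$, and $\tilde S_K=P-K^2/n$. The dependence on $d$ is suppressed. Then
\begin{align}\label{eq:taylor}
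\frac n2\log\frac{\tilde S_k+N_k}{\tilde S_{k-1}+N_k}=\log|\cM_k|-\sqrt n\,a^d_k+O(1).
\end{align}

{\em Codebook.} Form a tree whose nodes at level $j$ are the tuples $(d,i,m_K,\ldots,m_j)$, with $d\le D$ and $i\le n^2$. The nodes at level $K$ are the children of the root, and those at level~1 are the leaves. Each node at level $j$ receives a vector $\xi_j$, drawn independently given the higher levels. Its law has the density $\gamma_{\tilde S_j-\tilde S_{j-1}}$ conditioned on
\begin{align}\label{eq:shell}
\bigl||\xi_j|^2-n(\tilde S_j-\tilde S_{j-1})\bigr|\le1,\qquad|\langle\xi_j,\xi_l\rangle|\le1\ \text{ for each ancestor's vector }\xi_l.
\end{align}
For large $n$, this event has probability at least $n^{-K-1}$. To see this, fix a $K$-dimensional subspace containing the ancestors' vectors. The component of the Gaussian vector in it has norm at most $1/n$ with probability of order $n^{-K}$. Independently, the squared norm of the orthogonal component is within $\frac12$ of $n(\tilde S_j-\tilde S_{j-1})$ with probability of order $n^{-1/2}$.

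Along the path to a leaf, put $v_j=\xi_1+\cdots+\xi_j$. The codeword of the leaf is $v_K$. By \eqref{eq:shell}, $|\langle v_j,v_l\rangle-n\min(\tilde S_j,\tilde S_l)|\le K^2$. In particular, $|v_K|^2\le nP$.

{\em Decoding.} Receiver $k$ descends from the root to level $k$. Let $y$ be its observation minus the vectors already selected. It moves to the child at level $j$ whose vector $\xi$ satisfies
\begin{align}\label{eq:test}
\log\frac{\gamma_{\tilde S_{j-1}+N_k}(y-\xi)}{\gamma_{\tilde S_j+N_k}(y)}\ge\log|\cM_j|+n^{1/4},
\end{align}
where the powers correspond to the index $d$ of that child. It declares an error unless exactly one child passes.

A \emph{false alarm} occurs if, for some receiver, a wrong child of a node on the true path passes the test made at that node. Given the ancestors' vectors, the vector of such a child is independent of $y$ and has density at most $n^{K+1}\gamma_{\tilde S_j-\tilde S_{j-1}}$. The ratio in \eqref{eq:test} thus has mean at most $n^{K+1}$. By Markov's inequality and the union bound, the probability of a false alarm, averaged over codebooks, is at most $\delta_n=K^2Dn^{K+3}e^{-n^{1/4}}$.

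For the true child, the left side of \eqref{eq:test} equals
\begin{align*}
\frac n2\log\frac{\tilde S_j+N_k}{\tilde S_{j-1}+N_k}+\sqrt n\left(\frac{\Gamma_{N_k}(v_j,Z_k)}{\tilde S_j+N_k}-\frac{\Gamma_{N_k}(v_{j-1},Z_k)}{\tilde S_{j-1}+N_k}\right)+O(1).
\end{align*}
If $j>k$, then $N_k<N_j$, so the first term exceeds $nR_j$ by a positive multiple of $n$. The test is then passed with probability tending to one. If $j=k$, then by \eqref{eq:taylor} the test reads $W^{(n)}_k\ge a^d_k$, up to a term that vanishes in probability. Lemma~\ref{l:clt} shows that the true children pass all tests of the receivers in $\mathcal I$ with probability tending to $\Psi_{\mathcal I}(a^d)$. The convergence is uniform over codebooks and leaves, since the lemma applies to every sequence of them.

{\em Maximal error.} We use a variant of the argument of Willems \cite{Willems}. Fix a codebook whose false-alarm probability, averaged over the leaves, is at most $\delta_n$. Call a leaf bad if its false-alarm probability exceeds $2D\delta_n$. Let $\beta_{d,i}$ be the fraction of bad leaves among those with indices $(d,i)$. For each $d$, the average of $\beta_{d,i}$ over $i$ is at most $\frac12$.

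Draw independent uniform shifts $\pi_1,\ldots,\pi_{n^2}\in\prod_k\cM_k$. For fixed $(d,m)$, all the leaves $(d,i,m+\pi_i)$ are bad with probability $\prod_i\beta_{d,i}\le2^{-n^2}$. There are only $e^{O(n)}$ pairs $(d,m)$. Hence some choice of shifts provides a good leaf $(d,i,m+\pi_i)$ for every pair, and the $d$th encoder maps $m$ to the codeword of that leaf. Receiver $k$ reads $i$ and the $k$th entry of $m+\pi_i$ from the node it reaches, and subtracts the shift. Since $\delta_n\to0$, the proposition follows.

\end{document}
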